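# Every non-trivial smooth time-change of almost every nilflow is mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any compact nilmanifold of step at least two, almost every nilflow has the following property. Each smooth time-change is either smoothly conjugate to the nilflow, or mixing of all orders with an explicit decay of correlations. A single integral decides which case occurs. This answers four problems of Avila, Forni, Ravotti and Ulcigrai for almost every nilflow. On Heisenberg nilmanifolds of any dimension the decay is polynomial, which proves a conjecture of Avila, Forni and Ulcigrai for almost every frequency.

## 1. Introduction

Let $M=\Gamma\backslash G$ be a compact nilmanifold of step $k\ge2$, with $G$ connected and simply connected. Let $\mathfrak g$ be the Lie algebra and $\mu$ the Haar probability measure. For $X\in\mathfrak g$ put
$$\phi_t(x)=xe^{tX},\qquad S_tf=\int_0^tf\circ\phi_s\,ds.$$

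A *smooth time-change* is the flow $\psi_t$ of $V=X/\rho$, where $\rho\in C^\infty(M)$ is positive and $\int\rho\,d\mu=1$. It preserves $\nu=\rho\mu$. It is *smoothly trivial* if $\rho-1=Xu$ with $u$ smooth. It is *measurably trivial* if $S_t(\rho-1)=u\circ\phi_t-u$ with $u$ measurable. Trivial time-changes are isomorphic to the nilflow, so they are not weakly mixing.

### Previous results

* Avila, Forni and Ulcigrai [AFU] treated uniquely ergodic Heisenberg nilflows in dimension three. Within a dense class, every time-change is smoothly trivial or mixing. They conjectured polynomial decay of correlations under a Diophantine condition.
* After work of Ravotti [Ra], Avila, Forni, Ravotti and Ulcigrai [AFRU] treated all uniquely ergodic nilflows of step at least two. Within a dense class of fibrewise trigonometric polynomials, every time-change is measurably trivial or mixing. They obtain no rate and no criterion for triviality.
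* Forni and Kanigowski [FK1] obtained rates for a generic set of time-changes in dimension three. The rate is polynomial for frequencies of bounded type, which form a null set. For almost every frequency it is $t^{-1/(1+\log^\delta t)}$, for any $\delta>1/2$.
* In dimension three and for bounded type, they also showed [FK2] that every non-trivial time-change is mildly mixing, and that the mixing ones are mixing of all orders.

Four problems are posed in [AFRU, §1.4]:

1. Is *every* measurably non-trivial smooth time-change mixing? This is stated there as open even in the Heisenberg case.
2. Describe effectively the measurably trivial time-changes in higher step.
3. Prove quantitative mixing estimates under a Diophantine condition.
4. Prove that the mixing time-changes are mixing of all orders.

### Results

For $f\in C^\infty(M)$, let $f^\perp$ be its component orthogonal to the functions on the torus $M/[G,G]$. With $(\cdot,\cdot)$ the inner product of $L^2(\mu)$, put
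$$\sigma^2(f)=\int_{\mathbb R}(f^\perp\circ\phi_s,f^\perp)\,ds.$$
For almost every $X$ this converges and is non-negative (Lemma 1).

**Theorem A.** *For Lebesgue-almost every $X\in\mathfrak g$, every smooth time-change satisfies the following.*

1. *If $\sigma(\rho)=0$, it is smoothly trivial.*
2. *If $\sigma(\rho)>0$, it is not measurably trivial, and it is mixing of all orders. For each $\varepsilon>0$ there is $C$ such that, for all $f,g\in C^1(M)$ and $t\ge2$,*
$$\Big|\int (f\circ\psi_t)\,g\,d\nu-\int f\,d\nu\int g\,d\nu\Big|\le C(\log t)^{-1/4+\varepsilon}\|f\|_{C^1}\|g\|_{C^1}.$$

The main step is a lower bound for ergodic integrals on sets of large measure. The lack of such bounds in higher step is pointed out in [AFRU].

**Theorem B.** *For almost every $X$, every real $h\in C^\infty(M)$ with $\sigma(h)>0$, and every $\varepsilon\in(0,1/4)$, there is $C$ such that*
$$\sup_{b\in\mathbb R}\ \mu\{|S_th-b|\le t^{1/2-\varepsilon}\}\le C(\log t)^{-1/4+\varepsilon}\qquad(t\ge2).$$

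**Theorem C.** *Let $G$ be a Heisenberg group of any dimension. For almost every $X$, Theorems A and B hold with $(\log t)^{-1/4+\varepsilon}$ replaced by $t^{-\delta}$. Here $\delta>0$ depends on $(X,\rho)$ and on $(X,h,\varepsilon)$ respectively. In dimension three this also holds for every $X$ of bounded type.*

**Scope.** Some arithmetic condition is necessary. Certain Liouville flows on $\mathbb T^2$ have smooth time-changes that are weakly mixing but not mixing (see [AFU, §1]). Their pull-backs to the Heisenberg nilmanifold are not mixing. They are not measurably trivial either, because nilflows have no non-trivial weakly mixing factor.

The full-measure condition in Theorems A and B is not explicit, and it concerns $X$ itself rather than only its toral frequency. I do not prove a polynomial rate outside the Heisenberg case. I work with $C^\infty$ time-changes, while [FK1, FK2] allow finite regularity.

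A recent preprint [O] states that mixing always implies mixing of all orders. Section 7 gives a short proof for our flows that does not use it.

**Method.** The starting point is Kim's study of Bufetov functionals [K], which builds on [B, FK1, CF]. There, ergodic integrals are treated as finitely additive functions of orbit pieces that scale with exponent $1/2$. They satisfy a sharp $L^2$ lower bound, and a transverse translation acts on them by a central twist. Kim combines these facts with transverse analyticity to bound sublevel sets for bounded type.

Analyticity is not available for general smooth functions, and renormalization is not available in higher step. We keep the additivity, the $L^2$ scaling and the twist. In place of analyticity we use roughness along the flow: a function whose increments have size $\sqrt u$ at many scales $u$ has small sublevel sets.

## 2. Square-mean estimates

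Elements $W\in\mathfrak g$ act as divergence-free vector fields, and we use them to define the $C^r$ norms. Write $R_Wf(x)=f(xe^W)$, $e(s)=e^{2\pi is}$ and $\langle s\rangle=1+|s|$. The norm of $L^p(\mu)$ is $\|\cdot\|_p$. The symbol $\|f\|_*$ denotes a $C^r$ norm whose order is independent of $f$ and may increase from line to line.

Let $\mathfrak g_1=\mathfrak g$, $\mathfrak g_{j+1}=[\mathfrak g,\mathfrak g_j]$ and $M_j=M/\exp\mathfrak g_{j+1}$. Then $M_j\to M_{j-1}$ is a principal bundle for a central torus with Lie algebra $\mathfrak g_j/\mathfrak g_{j+1}$. Let $\mathcal V_j$ be the space of smooth functions on $M_j$ with zero average on each fibre. We have an orthogonal, $G$-invariant splitting
$$C^\infty(M)=\mathbb C\oplus\mathcal V_1\oplus\dots\oplus\mathcal V_k,\qquad f=\textstyle\int f+f_1+\dots+f_k.$$

The characters of the fibre torus form a lattice of linear forms $\chi$ on $\mathfrak g_j/\mathfrak g_{j+1}$. A *harmonic* of character $\chi\neq0$ is an $f\in\mathcal V_j$ with $R_Wf=e(\chi(W))f$ for all $W\in\mathfrak g_j$.

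Fix a large $A=A(M)$. Call $Z\in\mathfrak g_j$ *Diophantine* if, for some $c>0$, we have $|\chi(Z)|\ge c|\chi|^{-A}$ for all characters $\chi\ne0$. In that case, by Fourier series, each $f\in\mathcal V_j$ equals $Zf'$ with $f'\in\mathcal V_j$ and $\|f'\|_{C^r}\le C_r\|f\|_*$.

Call $X$ *admissible* if it is Diophantine at level $1$ and, for each $2\le j\le k$, there is $Y_j\in\mathfrak g_{j-1}$ such that $Z_j=[X,Y_j]$ is Diophantine.

Almost every $X$ is admissible, with the $Y_j$ independent of $X$. Indeed, brackets span $\mathfrak g_j$, so for $\chi\ne0$ the bilinear forms $\chi([X,Y])$ on $\mathfrak g\times\mathfrak g_{j-1}$ have norms bounded below. In a bounded region, the set where such a form has modulus at most $\eta$ therefore has measure $O(\sqrt\eta)$. Borel–Cantelli and Fubini give the claim. Admissible nilflows are uniquely ergodic [AGH].

When working at level $j\ge2$, we pass to $M_j$ and write $Y=Y_j$ and $Z=Z_j$. There $Z$ is central, so
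$$
\begin{gathered}
R_{yY}(f\circ\phi_s)=(R_{yY-syZ}f)\circ\phi_s,\qquad
Y(f\circ\phi_s)=(Yf-sZf)\circ\phi_s,\\
XR_{yY}f=R_{yY}(Xf+yZf).
\end{gathered}\tag{1}
$$
Splitting $[0,v]$ into dyadic subintervals of $[0,u]$ gives, for any measure-preserving flow,
$$\Big\|\sup_{0\le v\le u}|S_vf|\Big\|_p\le\sum_{i\ge0}2^{i/p}\|S_{2^{-i}u}f\|_p.\tag{2}$$
The same bound holds for $S_{-v}$ with an extra factor $2$.

The next lemma is essentially known; compare [FF2].

**Lemma 1.** *Let $X$ be admissible.*

(a) *For $j\ge2$, $f,g\in\mathcal V_j$ and every $N$,*
$$|(f\circ\phi_s,g)|\le C_N\langle s\rangle^{-N}\|f\|_*\|g\|_*.$$

(b) *If $f$ is smooth with mean zero, then $\|S_tf\|_2\le C\sqrt t\,\|f\|_*$ for $t\ge0$. For $t\ge2$,*
$$\Big\|\sup_{|s|\le t}|S_sf|\Big\|_2\le C\sqrt t\,\log t\,\|f\|_*.$$

(c) *If $f$ is smooth with mean zero and $\sigma(f)=0$, then $f=Xu$ with $u$ smooth.*

*Proof.* (a) If $f=Zf'$, then (1) gives $s\,f\circ\phi_s=(Yf')\circ\phi_s-Y(f'\circ\phi_s)$. Iterating,
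$$s^Nf\circ\phi_s=\sum_{i=0}^NY^i(f^{(i)}\circ\phi_s),\qquad\|f^{(i)}\|_\infty\le C_N\|f\|_*.\tag{3}$$
Pair with $g$ and integrate by parts.

It follows that
$$\int_{\mathbb R}(f\circ\phi_s,g)\,ds=\lim_{t\to\infty}t^{-1}(S_tf,S_tg)$$
is a continuous non-negative Hermitian form on $\mathcal V_j$. For general smooth $f$ we have $\sigma^2(f)=\sum_{j\ge2}\sigma^2(f_j)$.

(b) The component $f_1$ is a smooth coboundary, and (a) handles the other components. For the maximal bound use (2), with the trivial estimate for times below $1$.

(c) We may assume $f\in\mathcal V_j$ with $j\ge2$. Cauchy–Schwarz for the above form gives $\int_{\mathbb R}(f\circ\phi_s,g)\,ds=0$ for every smooth $g$. So
$$u=-\int_0^\infty f\circ\phi_s\,ds=\int_{-\infty}^0f\circ\phi_s\,ds$$
is a well-defined distribution on $M_j$, and $Xu=f$.

Let $D$ be a product of elements of $\mathfrak g$. Then $v_s=D(f\circ\phi_s)$ is a finite sum $\sum_ps^p(D_pf)\circ\phi_s$ with $D_pf\in\mathcal V_j$. Let $P$ be the average of $R_{yY}$ against a smooth probability density supported in $|y|\le1$. By (3), $\|Pv_s\|_2$ decays faster than any power of $s$. Hence $PDu\in L^2$, and
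$$\|PDu\|_2^2=-\int_0^\infty\!\!\int_{-\infty}^0(Pv_s,Pv_{s'})\,ds'\,ds.$$

By (1), $Pv_s=\sum_ps^pf_{p,s}\circ\phi_s$, where the $f_{p,s}\in\mathcal V_j$ are bounded in every $C^r$, uniformly in $s$ and $P$. In the double integral $|s-s'|=|s|+|s'|$, so (a) bounds it independently of $P$. Letting $P$ tend to the identity gives $Du\in L^2$. Thus $u$ is smooth. ∎

**Reduction.** Let $h$ be real with $\sigma(h)>0$, and let $j\ge2$ be the largest index with $\sigma(h_j)>0$. By Lemma 1(c),
$$h=h'+Xu,\tag{4}$$
where $u$ is smooth and $h'$ is the fibre average of $h$ over $M\to M_j$.

Moreover $\sigma(Z_jh')>0$. To see this, expand $h_j$ in harmonics $h_\chi$. Then $\sigma^2(h_j)=\sum\sigma^2(h_\chi)$ and $\sigma^2(Z_jh')=\sum4\pi^2\chi(Z_j)^2\sigma^2(h_\chi)$.

## 3. Concentration of a square function

For $n\ge1$ put $T_n=\exp(e^{\sqrt n})$ and $J_n=\log(T_{n+1}/T_n)$. Then $1\le J_n\le\log T_n$. Define
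$$Q_n(f)=\int_{T_n}^{T_{n+1}}|S_uf|^2\,\frac{du}{u^2},\qquad
\mathcal N_n(f)=\sup_{T_n\le u\le T_{n+1}}\frac{|S_{-u}f|}{\sqrt u}.$$

**Proposition 2.** *For almost every $X$ there is $C$ such that, for all $n$, all $j\ge2$ and all $f\in\mathcal V_j$,*
$$\|Q_n(f)-\sigma^2(f)J_n\|_2+\|\mathcal N_n(f)\|_4^2\le Cn\sqrt{J_n}\,\|f\|_*^2.$$

*Proof.* Fix $j$ and work on $M_j$, with $Y$ chosen independently of $X$. Take any $X$ for which $Z=[X,Y]$ is Diophantine. We average over the line $X_w=X+wY$, along which $[X_w,Y]=Z$ is constant.

Fix $0\le\omega\in C_c^\infty(\mathbb R)$, and let $\mathbb E$ denote integration against $\omega(w)\,dw\,d\mu(x)$. Under $\mathbb E$, the flow is that of $X_w$.

In Steps 1–3, $f$ and $g$ are harmonics of characters $\chi$ and $\chi'$. Put $\alpha=\chi(Z)$ and $\beta=\chi'(Z)$. We write $C_*$ for constants bounded by a fixed polynomial in $|\chi|$, $|\chi'|$, $\|f\|_{C^{12}}$ and $\|g\|_{C^{12}}$, whose degree depends only on $M$. Thus $|\alpha|^{\pm1},|\beta|^{\pm1}\le C_*$. Also $|\alpha-\beta|^{-1}\le C_*$ when $\chi\ne\chi'$.

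**Step 1: four-point correlations.** Put
$$I(s_1,s_2,s_3,s_4)=\mathbb E\big[(f\circ\phi_{s_1})(\bar g\circ\phi_{s_2})(\bar f\circ\phi_{s_3})(g\circ\phi_{s_4})\big],$$
$$a=s_1-s_3,\quad b=s_2-s_4,\quad c=\tfrac12(s_1+s_3-s_2-s_4),\quad\ell=\alpha a-\beta b.$$
We claim that
$$|I|\le C_*\langle\ell\rangle^{-4}\big(\langle a\rangle^{-4}+\langle c\rangle^{-4}\big).\tag{5}$$

A common shift of the $s_i$ does not change $I$. So we may take $s_1,s_3=c\pm a/2$ and $s_2,s_4=\pm b/2$. Replace $x$ by $xe^{yY}$, and average in $y$ against a fixed smooth, compactly supported probability density. We have
$$e^{yY}e^{sX_w}=e^{sX}e^{(y+sw)Y}e^{-(sy+s^2w/2)Z}.$$
The integrand therefore becomes $e(-\ell y-\alpha acw)$ times an amplitude. The amplitude is the product of the two cutoffs and four factors such as $f(xe^{s_1X}e^{(y+s_1w)Y})$.

Each $y$-derivative of the amplitude costs a bounded factor. Each $w$-derivative costs at most $\Delta=1+|a|+|b|+|c|$. Integration by parts gives
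$$|I|\le C_*\langle\ell\rangle^{-8}\big(1+|\alpha ac|/\Delta\big)^{-4}.$$
Since $b=(\alpha a-\ell)/\beta$, we have $\Delta\le C_*\langle\ell\rangle(1+|a|+|c|)$. Finally,
$$\Big(1+\frac{|ac|}{1+|a|+|c|}\Big)^{-1}=\frac{1+|a|+|c|}{\langle a\rangle\langle c\rangle}\le\langle a\rangle^{-1}+\langle c\rangle^{-1}.$$
This proves (5).

Regard the two terms of (5) as kernels between $(s_1,s_2)$ and $(s_3,s_4)$. In either pair of variables, the map to $(\ell,a)$ has Jacobian $|\beta|$, and the map to $(\ell,c)$ has Jacobian $|\alpha-\beta|/2$. By Schur's test, the first kernel has norm at most $C_*$ on $L^2(\mathbb R^2)$. So does the second if $\chi\ne\chi'$.

If $\chi=\chi'$, then $\ell/\alpha$ and $2c$ are the difference and the sum of $s_1-s_2$ and $s_3-s_4$. The second kernel is then at most $C_*\langle s_1-s_2\rangle^{-2}\langle s_3-s_4\rangle^{-2}$.

In all cases, for every bounded, compactly supported $\kappa\ge0$,
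$$\mathbb E\Big|\iint\kappa(s,s')(f\circ\phi_s)(\bar g\circ\phi_{s'})\,ds\,ds'\Big|^2
\le C_*\iint\kappa^2+C_*\Big(\iint\frac{\kappa(s,s')}{\langle s-s'\rangle^2}\Big)^2.\tag{6}$$

**Step 2: the maximal function.** Taking $\kappa=1_{[0,u]^2}$ and $g=f$ in (6) gives $\mathbb E|S_uf|^4\le C_*u^2$. By (2) with $p=4$,
$$\mathbb E\sup_{0\le v\le u}|S_{-v}f|^4\le C_*u^2.$$
Covering $[T_n,T_{n+1}]$ by $O(J_n)$ intervals $[u/2,u]$, we get
$$\mathbb E\,\mathcal N_n(f)^4\le C_*J_n.\tag{7}$$

**Step 3: the part far from the diagonal.** For any continuous $F$,
$$Q_n(F)=\iint\kappa_n(s,s')(F\circ\phi_s)(\bar F\circ\phi_{s'})\,ds\,ds',$$
where $\kappa_n=\max(s,s',T_n)^{-1}-T_{n+1}^{-1}$ on $[0,T_{n+1}]^2$ and $\kappa_n=0$ elsewhere. Direct integration gives
$$\iint\kappa_n^2\le1+2J_n,\qquad\int\kappa_n(s+v,s)\,ds\le1+J_n\quad\text{for all }v.$$
Let $Q_n^{\rm far}(\cdot,\cdot)$ be the sesquilinear expression with kernel $\kappa_n1_{|s-s'|>J_n}$. For this kernel the last integral in (6) is at most $2$. Hence
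$$\mathbb E|Q_n^{\rm far}(f,g)|^2\le C_*J_n.\tag{8}$$

**Step 4: one null set for all functions.** Take an orthonormal basis $(e_p)$ of $L^2(M_j)$, ordered by eigenvalue, of joint eigenfunctions of a left-invariant Laplacian and the fibre torus. By Weyl's law and elliptic estimates, the characters and each $C^r$ norm of $e_p$ grow polynomially in $p$. Also $|(f,e_p)|\le C_Np^{-N}\|f\|_*$ for smooth $f$ and every $N$.

Keep only the indices with $e_p\in\mathcal V_j$, and put
$$\Sigma(X)=\sum_{n,p,q}\frac{\|Q_n^{\rm far}(e_p,e_q)\|_2^2+\|\mathcal N_n(e_p)\|_4^4}{n^2J_n\,(pq)^{A'}}.$$
For large $A'=A'(M)$, (7) and (8) give $\int\omega(w)\Sigma(X_w)\,dw<\infty$. Since $\omega$ is arbitrary, Fubini shows that $\Sigma(X)<\infty$ for almost every $X$.

Fix such an $X$ that is also admissible. Expanding any $f\in\mathcal V_j$ in the basis gives
$$\|Q_n^{\rm far}(f,f)\|_2+\|\mathcal N_n(f)\|_4^2\le Cn\sqrt{J_n}\,\|f\|_*^2.$$

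**Step 5: the part near the diagonal.** Put $g_v=(f\circ\phi_v)\bar f$ and $c_f(v)=\int g_v\,d\mu$. Then
$$Q_n(f)-Q_n^{\rm far}(f,f)=2\operatorname{Re}\int_0^{J_n}\!\!\int_{T_n}^{T_{n+1}}S_{u-v}g_v\,\frac{du}{u^2}\,dv.$$
Each $C^r$ norm of $g_v$ grows polynomially in $v$. So Lemma 1(b) gives
$$\|S_{u-v}g_v-u\,c_f(v)\|_2\le C\sqrt u\,\langle v\rangle^C\|f\|_*^2.$$
The double integral therefore equals $J_n\int_{-J_n}^{J_n}c_f$, up to an $L^2$ error $O(J_n^{C+1}T_n^{-1/2}\|f\|_*^2)$. By Lemma 1(a) and $J_n\le\log T_n$, this is $J_n\sigma^2(f)+O(\|f\|_*^2)$ in $L^2$. ∎

## 4. Proof of Theorem B

The next lemma is modelled on the Marcinkiewicz integral [S, Ch. I].

**Lemma 3.** *Let $F\in C^1(M)$ and $E=\{|F|\le\sqrt{T_n}\}$. Then*
$$\int_EQ_n(XF)\,d\mu\le6+4\int\mathcal N_n(XF)^2\,d\mu.$$

*Proof.* For $x\in E$ we have $|S_uXF(x)|^2\le2T_n+2|F(\phi_ux)|^2$. By invariance of $\mu$,
$$\int_EQ_n(XF)\,d\mu\le2+2\int|F(x)|^2\Big(\int_{T_n}^{T_{n+1}}1_E(\phi_{-u}x)\frac{du}{u^2}\Big)d\mu(x).$$
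Suppose the inner integral is non-zero, and let $d$ be the least $u\in[T_n,T_{n+1}]$ with $\phi_{-u}x\in E$. The inner integral is at most $1/d$, while
$$|F(x)|^2\le2T_n+2d\,\mathcal N_n(XF)(x)^2.$$
Their product is at most $2+2\mathcal N_n(XF)(x)^2$. ∎

### Removing one endpoint

This step needs only that $X$ is admissible. By (4) we may assume that $M=M_j$ and $\sigma(Zh)>0$. The reduction changes $S_th$ by $O(1)$, so for large $t$ it suffices to bound the measure of
$$E=\{|S_th-b|\le2t^{1/2-\varepsilon}\}.$$

Put $h_z=(R_{zZ}h-h)/z\in\mathcal V_j$. As $z\to0$, $h_z\to Zh$ in $C^\infty$. So there are $z_0\in(0,1]$ and $\sigma_0>0$ such that, for $0<z\le z_0$,
$$\sigma^2(h_z)\ge\sigma_0,\quad\text{and the }h_z\text{ are bounded in every }C^r.\tag{9}$$

Put $y=-z/t$ and $F_z=z^{-1}(R_{yY}S_th-S_th)$. By (1),
$$zXF_z=(R_{yY+zZ}h-h)\circ\phi_t-(R_{yY}h-h)+yR_{yY}S_t(Zh).$$
Lemma 1(b) then gives, uniformly in $z$,
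$$XF_z=h_z\circ\phi_t+r_z,\qquad\|r_z\|_2\le Ct^{-1/2}.\tag{10}$$

Let $E_z=\{x:xe^{-zY/t}\in E\}$. Cauchy–Schwarz applied to $z_0^{-1}\int_0^{z_0}1_{E_z}\,dz$ gives
$$\mu(E)^2\le\frac2{z_0}\int_0^{z_0}\mu(E\cap E_z)\,dz.$$
Put $K=4t^{(1-\varepsilon)/2}$. If $z\ge t^{-\varepsilon/2}$, then $|F_z|\le K$ on $E\cap E_z$. Hence
$$\mu(E)^2\le Ct^{-\varepsilon/2}+2\sup_{0<z\le z_0}\mu\{|F_z|\le K\}.\tag{11}$$

### Conclusion

Now let $X$ also satisfy Proposition 2. Choose $n$ with $T_{n+1}\le t<T_{n+2}$. Then
$$T_n=t^{1-o(1)},\qquad n=O((\log\log t)^2),\qquad J_n\ge\frac{c\log t}{\log\log t}.$$
In particular $K\le\sqrt{T_n}$ for large $t$.

By Cauchy–Schwarz, both $\int Q_n(r_z)\,d\mu$ and $\int\mathcal N_n(r_z)^2\,d\mu$ are at most $T_{n+1}\|r_z\|_2^2\le C$. Let $E'=\{|F_z|\le\sqrt{T_n}\}$. Using Proposition 2, (9), (10) and Lemma 3,
$$\sigma_0J_n\,\mu(E')-Cn\sqrt{J_n}\le\int_{E'}Q_n(h_z\circ\phi_t)\,d\mu
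\le C+C\int\mathcal N_n(h_z)^2\,d\mu\le Cn\sqrt{J_n}.$$
So $\mu(E')\le Cn/\sqrt{J_n}\le(\log t)^{-1/2+o(1)}$. Together with (11), this proves Theorem B. ∎

## 5. A polynomial bound on Heisenberg nilmanifolds

We prove the part of Theorem C that concerns Theorem B. We use renormalization and Sobolev constants as in [FF1, CF, K].

### Renormalization

Write $\mathfrak g=\mathbb R^{2m}\oplus\mathbb RZ_0$, using a symplectic basis that is rational for $\Gamma$. The group $Sp_{2m}(\mathbb R)$ acts on $G$ by automorphisms. The stabilizer $\Lambda$ of $\Gamma$ is commensurable with $Sp_{2m}(\mathbb Z)$, so it is a lattice. Conjugating the flow by a right translation, we may assume $X\in\mathbb R^{2m}$.

An element $\mathbf a\in Sp_{2m}(\mathbb R)$ is a frame with columns $X_1',\dots,X_m',Y_1',\dots,Y_m'$. Let $\mathbf d$ be the diagonal matrix for which $\mathbf a\mapsto\mathbf{ad}$ doubles $X_1'$, halves $Y_1'$ and fixes the other columns.

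Let $\|f\|_{\mathbf a,r}$ be the largest $L^2$ norm of a derivative of $f$ of order at most $r$ along the frame and $Z_0$. Put
$$B(\mathbf a)=\sup_{f\neq0}\|f\|_\infty/\|f\|_{\mathbf a,m+1}.$$
This function is finite, continuous and $\Lambda$-invariant, and $|\log B(\mathbf{ad})-\log B(\mathbf a)|$ is bounded.

By Birkhoff's theorem, $i^{-1}\log B(\mathbf{ad}^{-i})$ converges almost everywhere. It converges to $0$ in measure on $\Lambda\backslash Sp_{2m}(\mathbb R)$, so the limit is $0$. Hence $\sup_{i\ge0}2^{-i/4}B(\mathbf{ad}^{-i})$ is finite almost everywhere.

Choose a compact set $\mathcal K$ of frames, of positive measure, on which this supremum is bounded and whose first columns generate uniquely ergodic nilflows. By Moore's theorem, $\mathbf d$ acts ergodically on $\Lambda\backslash Sp_{2m}(\mathbb R)$. So almost every $X$ is admissible and is the first column of a frame $\mathbf a$ for which
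$$\mathcal G=\{n\ge0:\mathbf{ad}^n\in\Lambda\mathcal K\}$$
has a positive natural density. By construction,
$$B(\mathbf{ad}^i)\le C\,2^{(n-i)/4}\qquad(n\in\mathcal G,\ 0\le i\le n).\tag{12}$$

If $m=1$ and $X$ has bounded type, then $X$ is admissible and the forward orbit of $\Lambda\mathbf a$ is bounded. In that case take for $\mathcal K$ a compact lift of the orbit closure. It contains no rational first column, since such frames have divergent orbits. Then $\mathcal G$ contains every $n\ge0$, and (12) holds.

### Self-similar bounds

For $\eta\in C_c^\infty(\mathbb R)$, $L=2^n\ge1$ and $f\in\mathcal V_2$, put
$$W_L^\eta f=L^{-1/2}\int\eta(s/L)\,f\circ\phi_s\,ds.$$
Lemma 1(a) gives $\|W_L^\eta f\|_2\le C_\eta\|f\|_*$. Moreover,
$$LX\,W_L^\eta f=-W_L^{\eta'}f,\qquad
L^{-1}Y_1'\,W_L^\eta f=L^{-1}W_L^\eta(Y_1'f)-W_L^{s\eta(s)}(Z_0f).$$
The other frame vectors and $Z_0$ commute with $W_L^\eta$. Hence
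$$\|W_L^\eta f\|_{\mathbf{ad}^n,r}\le C_{\eta,r}\|f\|_*,\tag{13}$$
uniformly for $\eta$ in bounded subsets of $C_c^\infty(\mathbb R)$.

**Lemma 4.** *There are $C,c,A_0>0$ with the following property. Let $n\in\mathcal G$ be large, $L=2^n$, $x\in M$ and $0<z\le z_0$. Then:*

(a) *$|S_uh_z(x)|\le C(uL)^{1/4}$ for $0\le u\le L$;*

(b) *the function $u\mapsto S_uh_z(x)$ oscillates by at least $c\sqrt L$ on every interval of length $A_0L$.*

*Proof.* (a) The case $u\le1$ is trivial, so let $2^{p-1}<u\le2^p$ with $p\ge1$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $\eta(s)=\vartheta(s)-\vartheta(s/2)$. Up to a bounded function supported in $[-1,1]$,
$$1_{[0,\infty)}(s)=\sum_{i=0}^{p-1}\eta(s/2^i)+\vartheta(s/2^p).$$
Subtract the translate of this identity by $u$. The two final terms combine to $\eta_u(s/2^p)$, with $\eta_u$ in a bounded subset of $C_c^\infty$. By (12) and (13),
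$$\|S_uh_z\|_\infty\le C+C\sum_{i=0}^p2^{i/2}B(\mathbf{ad}^i)\le C\,2^{(p+n)/4}.$$

(b) Fix a real $\eta\in C_c^\infty(0,1)$ with $\int\eta^2=1$, and put $w=W_L^\eta h_z$. By Lemma 1(a) and (9),
$$\|w\|_2^2=\sigma^2(h_z)+O(1/L)\ge\sigma_0/2.$$
Write $\mathbf{ad}^n=\gamma\mathbf a'$ with $\gamma\in\Lambda$ and $\mathbf a'\in\mathcal K$. By (13) and Sobolev embedding, $w\circ\gamma$ is bounded in $C^1$, uniformly in $n$ and $z$. The map $\gamma$ carries the flow of the first column of $\mathbf a'$ to the flow of $LX$.

The flows coming from $\mathcal K$ equidistribute uniformly. Indeed, any weak limit of their long orbit averages is invariant under one of these flows, so it equals $\mu$. Apply this to $(w\circ\gamma)^2$. We obtain $A_1$ such that every $X$-orbit segment of length $A_1L$ contains a point $x'$ with $w(x')^2\ge\sigma_0/4$.

Integration by parts gives
$$w(x')=-L^{-3/2}\int\eta'(s/L)\,S_sh_z(x')\,ds.$$
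So $\sup_{0\le s\le L}|S_sh_z(x')|\ge c\sqrt L$. Take $A_0=A_1+1$. ∎

### Sublevel sets

Keep $F_z$ and $K$ from Section 4. Let $T$ be a power of $2$ comparable to $t^{1-3\varepsilon/4}$. For any $x'\in M$ and $b'\in\mathbb R$, consider
$$\mathcal E=\{u\in[0,T]:|S_uh_z(x')-b'|\le2K\}.$$

Let $n\in\mathcal G$ and $L=2^n$ satisfy $c\sqrt L>8K$. By Lemma 4(b), each interval of length $A_0L$ contains a point where $|S_uh_z(x')-b'|\ge c\sqrt L/2$. By Lemma 4(a), this quantity stays above $2K$ within a fixed small multiple of $L$ from that point.

So there is a fixed integer $q$ such that every dyadic interval of length $2^{n+q}$ contains a dyadic interval of length $2^{n-q}$ that misses $\mathcal E$.

We have $K^2=16t^{1-\varepsilon}$, and $\mathcal G$ has a positive density. Hence for large $t$ there are at least $c'\log t$ such values of $n$, spaced at least $2q$ apart, with $2^{n+q}\le T$. Removing the gaps one scale at a time gives
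$$|\mathcal E|/T\le(1-4^{-q})^{c'\log t}=t^{-\delta'},\qquad\delta'>0.$$

By (10) and Chebyshev's inequality, $S_T|r_z|(x)\le K$ outside a set of measure $Ct^{-\varepsilon/2}$. For the remaining $x$, and for $0\le u\le T$, the inequality $|F_z(\phi_ux)|\le K$ implies $|S_uh_z(\phi_tx)+F_z(x)|\le2K$. Therefore
$$\mu\{|F_z|\le K\}=\int\frac{|\{u\in[0,T]:|F_z(\phi_ux)|\le K\}|}{T}\,d\mu(x)\le Ct^{-\varepsilon/2}+t^{-\delta'}.$$
By (11), Theorem B holds with a polynomial bound. ∎

## 6. Decay of correlations

Let $X$ be admissible and satisfy the conclusion of Theorem B. If $\sigma(\rho)=0$, then Lemma 1(c) gives smooth triviality.

Suppose $\sigma(\rho)>0$. By Theorem B, the distributions of $S_t(\rho-1)$ are not tight. So the time-change is not measurably trivial.

If $\rho-\rho'=Xu$ and $\psi'$ is the flow of $X/\rho'$, then $x\mapsto\psi'_{u(x)}(x)$ smoothly conjugates $\psi$ to $\psi'$. By (4) we may therefore assume that $\rho$ is a function on $M_j$ and that $h=Z_j\rho$ has $\sigma(h)>0$. The flow $\psi$ then descends to every $M_l$ with $l\ge j$.

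Put $p(t)=\mu\{|S_th|\le t^{9/20}\}$. We prove that, for smooth $f$ with $\int f\,d\nu=0$ and for large $t$,
$$\Big|\int(f\circ\psi_t)\,g\,d\nu\Big|\le Cp(t)\|f\|_\infty\|g\|_\infty+Ct^{-1/25}\|f\|_*\|g\|_{C^1}.\tag{14}$$
The rates in Theorems A and C follow from (14) and our bounds on $p(t)$. For $f\in C^1$, first mollify $f$ at scale $t^{-c}$ with $c$ small.

Define $\tau=\tau(x,t)$ by $S_\tau\rho(x)=t$. Then $\psi_tx=\phi_\tau x$ and $\tau\le Ct$. Since $\tau-t=-S_\tau(\rho-1)$, Lemma 1(b) gives
$$\|\tau-t\|_2\le C\sqrt t\,\log t.\tag{15}$$

By linearity it suffices to treat two cases: $f$ is a function on $M_j$, or $f\in\mathcal V_l$ with $l>j$. In each case we work on the corresponding quotient, and write $\tilde g$ for the fibre average of $g\rho$ on that quotient.

### Case 1: $f$ is a function on $M_j$

We use shearing of central arcs, as in [AFU, FK1]. Put $a_t=S_\tau h$ and $b_t=S_th$. Differentiating $S_\tau\rho=t$ along $Z$ gives $(\rho\circ\psi_t)Z\tau=-a_t$. So for every smooth $\varphi$,
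$$Z(\varphi\circ\psi_t)=(Z\varphi)\circ\psi_t-a_t\,(V\varphi)\circ\psi_t.\tag{16}$$

Where $|\tau-t|\le t^{2/3}$, we have $|a_t-b_t|\le\sup_{|u|\le t^{2/3}}|S_uh|\circ\phi_t$. By (15), the complementary set has measure at most $Ct^{-1/3}\log^2t$. On that set use Cauchy–Schwarz and the bound $\|a_t-b_t\|_2\le C\sqrt t\log t$. Lemma 1(b) thus gives
$$\|a_t-b_t\|_1\le Ct^{1/3}\log^2t,\qquad\|Zb_t\|_2\le C\sqrt t.\tag{17}$$

Put $\theta=b_t/(b_t^2+t^{4/5})$. Then $1-\theta b_t=t^{4/5}/(b_t^2+t^{4/5})$, and (17) yields
$$\|\theta\|_\infty\le t^{-2/5},\qquad\|Z\theta\|_1\le Ct^{-3/10},\qquad\|1-\theta a_t\|_1\le p(t)+Ct^{-1/20}.$$
By (16) and integration by parts,
$$\int(V\varphi)\circ\psi_t\;\tilde g\,d\mu=\int\Big[(1-\theta a_t)\,\tilde g\,(V\varphi)\circ\psi_t+\theta\tilde g\,(Z\varphi)\circ\psi_t+Z(\theta\tilde g)\,\varphi\circ\psi_t\Big]d\mu.\tag{18}$$

Take $U=t^{1/10}$ and $\varphi=-\int_0^U(1-s/U)\,f\circ\psi_s\,ds$. Then
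$$f-V\varphi=\frac1U\int_0^Uf\circ\psi_s\,ds=\frac1U\,S_{\tau(\cdot,U)}(f\rho).$$
By Lemma 1(b), this has $L^2$ norm at most $Ct^{-1/20}\log t\,\|f\|_*$.

Also $\|V\varphi\|_\infty\le2\|f\|_\infty$. By (16) and $|a_s|\le Cs$,
$$\|\varphi\|_\infty+\|Z\varphi\|_\infty\le Ct^{1/5}\|f\|_{C^1}.$$
Inserting these bounds in (18) proves (14).

### Case 2: $f\in\mathcal V_l$ with $l>j$

This is a quantitative form of the "wrapping in the fibres" of [AFRU]. Take $Y=Y_l$ and $Z=Z_l$, and write $f=Zf'$. Now $Z\rho=0$, so (1) gives $(\rho\circ\psi_t)Y\tau=-S_\tau(Y\rho)$. Hence
$$Y(f'\circ\psi_t)=(Yf')\circ\psi_t-\tau\,f\circ\psi_t-S_\tau(Y\rho)\,(Vf')\circ\psi_t.$$
By (15) and Lemma 1(b),
$$\|t\,f\circ\psi_t+Y(f'\circ\psi_t)\|_2\le C\sqrt t\,\log t\,\|f\|_*.$$
Multiply by $\tilde g$, integrate by parts and divide by $t$. The correlation is $O(t^{-1/2}\log t\,\|f\|_*\|g\|_{C^1})$. This completes the proof of (14). ∎

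## 7. Mixing of all orders

The use of shearing to prove multiple mixing goes back to Marcus [M]; see also [KR]. We keep the notation of Case 1 and first take $M=M_j$.

Assume that mixing holds for $m\ge2$ sets. Consider a sequence of tuples $0=t_0<t_1<\dots<t_m$ whose gaps tend to infinity. Put
$$\theta=\Big(t_m^{4/5}+\sum_ib_{t_i}^2\Big)^{-1/2},\qquad v=(\theta b_{t_0},\dots,\theta b_{t_m}).$$
Then $v_0=0$ and $|v|\le1$. Since $p(t_m)\to0$, we have $|v|\to1$ in measure. By (17) and $|Vb_t|\le C$, each of the functions
$$\theta,\qquad Z\theta,\qquad\theta Zv_i,\qquad Vv_i,\qquad\theta a_{t_i}-v_i$$
tends to $0$ in $L^1$.

Put $\Pi(x)=(v(x),\psi_{t_0}x,\dots,\psi_{t_m}x)$, and let $\lambda$ be any weak limit of $\Pi_*\nu$. For every smooth $\Phi$,
$$\int V(\Phi\circ\Pi)\,d\nu=0,\qquad\int Z(\theta\rho\,\Phi\circ\Pi)\,d\mu=0.$$
Let $V^{(i)}$ denote $V$ acting on the $i$-th copy of $M$. Expanding with (16) and passing to the limit gives
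$$\int\sum_iV^{(i)}\Phi\,d\lambda=0,\qquad\int\sum_iv_iV^{(i)}\Phi\,d\lambda=0.$$
So $\lambda$ is invariant under the flows of these two vector fields, both of which fix $v$. Disintegrate $\lambda$ over $v$. Almost every $\lambda_v$ is invariant under the diagonal flow and under $\psi_{v_0s}\times\dots\times\psi_{v_ms}$.

By the induction hypothesis, the marginal of $\lambda$ on any proper subset of the $m+1$ copies of $M$ is a power of $\nu$. Such powers are ergodic for the diagonal flow, because $\psi$ is mixing. So almost every $\lambda_v$ has the same proper marginals.

Since $v_0=0$ and $|v|=1$, the set $I=\{i:v_i=0\}$ is non-empty and proper. The second flow is the identity on the coordinates in $I$. On the other coordinates it is ergodic for the product measure. The only joining of an identity with an ergodic flow is the product, so $\lambda_v=\nu^{\otimes(m+1)}$. This proves mixing for $m+1$ sets on $M_j$.

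To pass from $M_j$ to $M$ we use Rudolph's theorem [Ru]: a weakly mixing isometric extension of an $m$-fold mixing transformation is $m$-fold mixing. For $l>j$, the map $\psi_1$ on $M_l$ is a torus extension of $\psi_1$ on $M_{l-1}$. It is mixing by Section 6. By induction on $l$, the map $\psi_1$ on $M$ is mixing of all orders.

The same follows for the flow, by passing to subsequences along which the fractional parts of the $t_i$ converge. This completes the proofs of Theorems A and C. ∎

## References

[AFU] A. Avila, G. Forni, C. Ulcigrai, *Mixing for time-changes of Heisenberg nilflows*, J. Differential Geom. 89 (2011), 369–410.

[AFRU] A. Avila, G. Forni, D. Ravotti, C. Ulcigrai, *Mixing for smooth time-changes of general nilflows*, arXiv:1905.11628.

[AGH] L. Auslander, L. Green, F. Hahn, *Flows on Homogeneous Spaces*, Princeton, 1963.

[B] A. Bufetov, *Limit theorems for translation flows*, Ann. of Math. 179 (2014).

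[CF] S. Cosentino, L. Flaminio, *Equidistribution for higher-rank Abelian actions on Heisenberg nilmanifolds*, J. Mod. Dyn. 9 (2015).

[FF1] L. Flaminio, G. Forni, *Equidistribution of nilflows and applications to theta sums*, Ergodic Theory Dynam. Systems 26 (2006).

[FF2] L. Flaminio, G. Forni, *On the cohomological equation for nilflows*, J. Mod. Dyn. 1 (2007).

[FK1] G. Forni, A. Kanigowski, *Time-changes of Heisenberg nilflows*, arXiv:1711.05543.

[FK2] G. Forni, A. Kanigowski, *Multiple mixing and disjointness for time changes of bounded-type Heisenberg nilflows*, arXiv:1810.13319.

[K] M. Kim, *Limit theorems for higher rank actions on Heisenberg nilmanifolds*, arXiv preprint, July 2020.

[KR] A. Kanigowski, D. Ravotti, *Multiple mixing for parabolic systems*, arXiv:2410.13686.

[M] B. Marcus, *The horocycle flow is mixing of all degrees*, Invent. Math. 46 (1978), 201–209.

[O] OpenAI, *Rokhlin's multiple-mixing problem for one transformation*, preprint, September 2026, github.com/openai/math.

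[Ra] D. Ravotti, *Mixing for suspension flows over skew-translations and time-changes of quasi-abelian filiform nilflows*, Ergodic Theory Dynam. Systems 39 (2019), 3407–3436.

[Ru] D. Rudolph, *k-fold mixing lifts to weakly mixing isometric extensions*, Ergodic Theory Dynam. Systems 5 (1985), 445–447.

[S] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.
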